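\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmq}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dO}{\partial\Omega}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\bAi}{\mathbf{Ai}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\lp}{\lessapprox}

\begin{document}

\title[Sharp dispersion outside a strictly convex obstacle]{Sharp dispersive estimates for the wave and Schr\"odinger equations outside a strictly convex obstacle in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global in time dispersive estimates for the wave and Schr\"odinger equations outside an arbitrary smooth strictly convex obstacle, in every dimension, with Dirichlet or Neumann conditions. For $d\le3$ they are those of the whole space. For $d\ge4$ the loss at frequency $1/h$ is at most $h^{-(d-3)/3}$, which is the loss at the Poisson spot of a ball. We also show that the Euclidean $L^{q'}\to L^q$ decay of waves holds for all $2\le q<2(d-1)/(d-3)$, and that this exponent is sharp.
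\end{abstract}

\maketitle

\section{General setting}

Let $\Theta\subset\R^d$, $d\ge2$, be a strictly convex obstacle: a compact convex body whose boundary is $C^\infty$ and has positive principal curvatures. We place the origin in its interior and set $\Omega=\R^d\setminus\Theta$. We consider
\begin{equation}
(\partial_t^2-\Delta_\Omega)u=0,\qquad (i\partial_t+\Delta_\Omega)v=0\qquad\text{in }\R\times\Omega,
\end{equation}
where $\Delta_\Omega$ is either the Dirichlet or the Neumann Laplacian. For $\chi\in C_0^\infty(\frac12,2)$ and $h>0$, put
\[
W_h(t)=\chi(h\sqrt{-\Delta_\Omega})e^{it\sqrt{-\Delta_\Omega}},\qquad S_h(t)=\chi(h\sqrt{-\Delta_\Omega})e^{it\Delta_\Omega}.
\]
In the absence of an obstacle,
\begin{equation}\label{free}
\|W_h(t)\|_{L^1\to L^\infty}\lesssim \mathfrak d(h,t):=h^{-d}\Big(1+\frac{|t|}h\Big)^{-\frac{d-1}2},\qquad \|e^{it\Delta}\|_{L^1\to L^\infty}\lesssim|t|^{-d/2},
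\end{equation}
and the Strichartz estimates follow from these bounds \cite{KT}.

Outside a strictly convex Dirichlet obstacle, Strichartz estimates were proved by H.~Smith and C.~Sogge \cite{SS} for waves and by O.~Ivanovici \cite{Iv10} for the Schr\"odinger equation; see M.~Blair \cite{Bl} for Neumann waves. These proofs bypass \eqref{free}, and the nonlinear theory has had to do without it as well \cite{KVZ}. Inside a strictly convex domain, the exact loss in the short time dispersive estimate for waves is known \cite{ILP,ILLP}; see \cite{IS} for the Neumann condition.

Less is known about dispersion in the exterior, and the results concern the Dirichlet condition. D.~Li, H.~Smith and X.~Zhang \cite{LSZ} treated radial Schr\"odinger solutions outside a ball of $\R^3$. O.~Ivanovici and G.~Lebeau \cite{IL} announced \eqref{free} outside strictly convex obstacles of $\R^3$; the detailed version \cite{Iv20}, in its present form, is devoted to the ball. They also discovered that \eqref{free} fails outside a ball when $d\ge4$. A source at distance $h^{-1/3}$ produces behind the ball a bright spot, the Poisson spot, where the wave exceeds the Euclidean bound by a factor $h^{-(d-3)/3}$. F.~Iandoli and O.~Ivanovici \cite{II} proved \eqref{free} for waves outside a circular cylinder of $\R^3$, as a further model on the way to general boundaries.

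These works leave open whether the Poisson spot of the ball is the worst that diffraction can do, and what remains of \eqref{free} when $d\ge4$. We address both questions, with no symmetry assumption and for both boundary conditions.

Here is the idea. We estimate the outgoing Green function at frequency $k\sim1/h$, in a norm which controls both equations at once. If one of its two arguments is close to $\dO$, the Melrose--Taylor parametrix reduces it to a one-dimensional integral, and there is no loss in any dimension. Otherwise it is an integral over $\dO$ whose phase is the length of a broken path. We cut $\dO$ into cells on which this phase is essentially linear, and use convexity to count the cells where it does not oscillate. This avoids any classification of caustics. Only a thin strip around the apparent contour can contribute more than in \eqref{free}. Its width gives the $L^\infty$ bound, and its curvature gives the $L^q$ bound.

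We write $A\lesssim B$ for $A\le CB$, with $C$ independent of the frequency, the time and the points, and $A\sim B$ if also $B\lesssim A$. The letter $N$ denotes an arbitrarily large integer, on which constants may depend.

\begin{thm}\label{thm1}
Let $d\in\{2,3\}$. For either boundary condition, all $h>0$ and all $t\ne0$,
\[
\|W_h(t)\|_{L^1(\Omega)\to L^\infty(\Omega)}\lesssim\mathfrak d(h,t),\qquad \|e^{it\Delta_\Omega}\|_{L^1(\Omega)\to L^\infty(\Omega)}\lesssim|t|^{-d/2}.
\]
\end{thm}

\begin{thm}\label{thm2}
Let $d\ge4$. For either boundary condition, $0<h\le1$ and $t\neq0$,
\begin{align}
\|W_h(t)\|_{L^1\to L^\infty}&\lesssim\mathfrak d(h,t)\Big(1+h^{-\frac{d-3}3}\min\{1,h^{1/3}|t|\}^N\Big),\label{Wloss}\\
\|S_h(t)\|_{L^1\to L^\infty}&\lesssim|t|^{-d/2}\Big(1+h^{-\frac{d-3}3}\min\{1,h^{-2/3}|t|\}^N\Big).\label{Sloss}
\end{align}
For $h\ge1$ the last factors can be omitted. If $\Theta$ is a ball, $0\le\chi\not\equiv0$ and $h$ is small, the reverse inequalities hold for all $|t|\ge Ch^{-1/3}$ in \eqref{Wloss} and for all $|t|\ge Ch^{2/3}$ in \eqref{Sloss}.
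\end{thm}

\begin{thm}\label{thm3}
Let $d\ge4$ and $2\le q<\frac{2(d-1)}{d-3}$. For either boundary condition, all $h>0$ and all $t$,
\begin{equation}\label{Lq}
\|W_h(t)\|_{L^{q'}(\Omega)\to L^q(\Omega)}\lesssim\mathfrak d(h,t)^{1-2/q}.
\end{equation}
If $\Theta$ is a ball and $0\le\chi\not\equiv0$, this fails for every $q>\frac{2(d-1)}{d-3}$.
\end{thm}

Thus the Euclidean decay survives as long as its rate is slower than $1/|t|$. The proof of Theorem \ref{thm1} also extends the result of \cite{II} to any strictly convex cross-section and to the Neumann condition.

\begin{cor}\label{corcyl}
Let $\Theta\subset\R^2$ be strictly convex. Outside the cylinder $\Theta\times\R\subset\R^3$, with either boundary condition, $\|W_h(t)\|_{L^1\to L^\infty}\lesssim h^{-3}\min\{1,h/|t|\}$ for all $h>0$.
\end{cor}

\begin{rmq}
The Dirichlet case of Theorem \ref{thm1} for $d=3$ is the statement announced in \cite{IL}. The Dirichlet lower bounds of Theorem \ref{thm2} at the times $t\sim h^{-1/3}$ and $t\sim h^{2/3}$ are also due to \cite{IL,Iv20}. We do not decide the endpoint in Theorem \ref{thm3}, nor its analogue for the Schr\"odinger equation.
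\end{rmq}

\subsection{The Green function}
Set $n=d-1$. Let $G(x,y)=G(y,x)$ be the kernel of $(-\Delta_\Omega-(k+i0)^2)^{-1}$, and $G_0$ the corresponding kernel in $\R^d$. The kernel of $f(\sqrt{-\Delta_\Omega})$ is
\begin{equation}\label{stone}
\frac2\pi\int_0^\infty f(k)\,\im G(x,y)\,k\,dk .
\end{equation}
For $T\ge0$ and a function $F$ on $I_h=[\frac1{2h},\frac2h]$, let
\[
\|F\|_T=\inf\Big\{\int\Big(1+\frac{|s|}{T+h}\Big)^{2d}d|\mathsf m|(s)\ :\ F(k)=\int e^{iks}d\mathsf m(s)\text{ on }I_h\Big\}.
\]
By Fourier inversion, for real $\Psi$ with $|\Psi|\lesssim T+h$,
\begin{equation}\label{wiener}
\|e^{ik\Psi}\sigma\|_T\lesssim\max_{j\le2d+2}\sup_{I_h}|(k\partial_k)^j\sigma| .
\end{equation}
So, for phases linear in $k$, any bound obtained by stationary phase, or by integrating by parts and taking absolute values, holds in this norm. We use this without further comment.

\begin{dfn}
A function of $(k,x,y)$ is Euclidean if, on each $I_h$, it is a sum of boundedly many terms $F$ satisfying
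\begin{equation}\label{eucl}
\|F\|_T\lesssim h^{2-d}(1+T/h)^{-n/2},
\end{equation}
where $T=T(x,y)$ may depend on the term but not on $h$.
\end{dfn}
For example, $\im G_0$ is Euclidean with $T=|x-y|$.

\begin{prop}\label{main}
We have $\im G=F+F_*$, where $F$ is Euclidean and $F_*=0$ unless $d\ge4$ and $h\le1$. With $T=|x|+|y|$ and $\ell=\min\{|x|,|y|\}$, the term $F_*$ satisfies \eqref{eucl} with the additional factor
\begin{equation}\label{Pi}
\Pi=(h\ell)^{-\frac{d-3}2}\min\{1,h^{1/3}\ell\}^N,
\end{equation}
for a measure $\mathsf m$ supported in $|s|\gtrsim T$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm1}, of \eqref{Wloss} and of \eqref{Sloss}]
Insert a term satisfying \eqref{eucl} in \eqref{stone}. For waves, the $k$-integral at fixed $s$ is $O(h^{-2}(1+|t+s|/h)^{-N})$, and
\[
1+\frac{|t|}h\le\Big(1+\frac{|t+s|}h\Big)\Big(1+\frac Th\Big)\Big(1+\frac{|s|}{T+h}\Big).
\]
This gives the bound $\mathfrak d(h,t)$.

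For $S_h(t)$, the $k$-integral is $O(h^{-1}|t|^{-1/2})$ if $|s|\sim|t|/h$, and $O(h^{-2}(1+|t|/h^2+|s|/h)^{-N})$ otherwise. The contribution to the kernel is therefore at most a constant times
\[
h^{-d}(1+|t|/h^2)^{-N}+|t|^{-d/2}Z^{n/2}(1+Z)^{-2d},\qquad Z=\frac{|t|}{h(T+h)}.
\]
The sum over all dyadic $h$ is $O(|t|^{-d/2})$, since $Z$ at least doubles when $h$ is halved.

For $F_*$ we have $|s|\gtrsim\ell\gtrsim1$. The non-stationary bounds absorb $\Pi$, unless $\ell\lesssim|t|$ for waves, or $\ell\lesssim|t|/h$ for the Schr\"odinger equation. In those cases we use $\Pi\lesssim h^{-(d-3)/3}\min\{1,h^{1/3}\ell\}^N$, valid after renaming $N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corcyl}]
With $G$ the planar Green function, the kernel is a constant times
\[
\iint\chi(h\sqrt{k^2+\vartheta^2})\,e^{it\sqrt{k^2+\vartheta^2}+i(z-z')\vartheta}\,\im G\;k\,dk\,d\vartheta .
\]
Localize to $k\sim K\lesssim1/h$, use \eqref{eucl} at scale $1/K$, and let $X=|t|hK^2$. At fixed $s$, van der Corput's lemma in $\vartheta$ gives $K^2h^{-1}(1+X)^{-1/2}$. If $K|s|\ll X$, integration by parts in $k$ gives $K^2h^{-1}(1+X)^{-N}$. Hence the piece is $O(K^2h^{-1})$, and also at most a constant times
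\[
h^{-2}|t|^{-1}\big(X(1+X)^{-N}+Z^{1/2}(1+Z)^{-4}\big),\qquad Z=X/(1+KT).
\]
Both bounds can be summed over dyadic $K$.
\end{proof}

The paper is organized as follows. Section \ref{secpar} describes $G$ near the boundary. Section \ref{secnear} proves Proposition \ref{main} at high frequency when one point is close to $\dO$. Section \ref{secfar} treats the remaining points, and proves Theorem \ref{thm3} and the lower bounds. Section \ref{seclow} deals with small frequencies.

\section{Parametrix near the boundary}\label{secpar}

Until Section \ref{seclow}, $h\le h_0$ is small and $k\in I_h$; in cutoffs and weights we identify $k$ with $1/h$. The unit normal $\nu$ points into $\Omega$. Let $\mathsf B$ be the trace in the Dirichlet case and $\partial_\nu$ in the Neumann case, and let $\mathcal P$ be the corresponding outgoing Poisson operator. Then
\begin{equation}\label{scat}
G(\cdot,y)=G_0(\cdot,y)-\mathcal P\,\mathsf BG_0(\cdot,y).
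\end{equation}
We compactify $\overline\Omega$ by the coordinates $(y/|y|,1/|y|)$. For bounded $x$ away from $y$,
\begin{equation}\label{incident}
G_0(x,y)=\varkappa_y\,u_y(x),\qquad\varkappa_y=k^{\frac{d-3}2}|y|^{-n/2}e^{ik|y|},\qquad u_y=e^{ik\varphi_y}a .
\end{equation}
Here $\varphi_y(x)=|x-y|-|y|$ and the elliptic classical symbol $a$ are smooth up to $y=\infty$. The factor $\varkappa_y$ is Euclidean with $T=|y|$. Terms which are $O(k^{-\infty})$ with all derivatives, after removing this factor, are called negligible and are omitted from identities.

We use the classical theory of non-trapping obstacles \cite{MS,Va,MT}. On bounded sets, $\mathcal P$ and its $k$-derivatives are polynomially bounded. The semiclassical wave front set of $\mathcal Pf$ lies on the rays which leave the obstacle from that of $f$. Away from glancing, $\mathcal P$ is given by the usual hyperbolic and elliptic parametrices.

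A ray leaving $p\in\dO$ stays on the outer side of the tangent plane at $p$. Consequently, boundary data supported at distance at least $\varepsilon$ from $p_0\in\dO$ produce a negligible field within distance $c\varepsilon^2$ of $p_0$.

\subsection{The Melrose--Taylor parametrix}
Write $\eta=(\eta_1,\eta')\in\R\times\R^{n-1}$, $\partial_1=\partial_{\eta_1}$ and $\partial'=\partial_{\eta'}$. If $A$ solves Airy's equation, $\bA$ and $\bA'$ stand for $A(k^{2/3}\eta_1)$ and $A'(k^{2/3}\eta_1)$. The outgoing solution $A_+$ is recalled in the Appendix. The following is proved in \cite{MT85,MT}; see also \cite{Zw,SS} and \cite[Appendix A]{Ga}.

\begin{prop}\label{MTprop}
Let $p_0\in\dO$ and let $\xi_0$ be a unit tangent vector at $p_0$. Near $(p_0,0)\in\R^d\times\R^n$ there are smooth real functions $\theta,\zeta$ and classical symbols $a_0,a_1$ of order $0$ with the following properties.
\begin{itemize}
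\item We have $\nabla\theta(p_0,0)=\xi_0$. For $p\in\dO$, $\zeta=\eta_1$, $\partial_\nu\zeta<0$, $\partial_\nu\theta=0$, $\det\partial_p\partial_\eta\theta\ne0$, $a_0$ is elliptic and $a_1=0$.
\item The eikonal equations $|\nabla\theta|^2-\zeta|\nabla\zeta|^2=1$, $\nabla\theta\cdot\nabla\zeta=0$ and the transport equations, which together express that
\[
e_\eta[A]=e^{ik\theta}\big(a_0A(k^{2/3}\zeta)+k^{-1/3}a_1A'(k^{2/3}\zeta)\big)
\]
is annihilated by $\Delta+k^2$, hold in $\{\zeta\le0\}$ and to infinite order on $\dO$.
\item Let $J_0F=\int e^{ik\theta}a_0F\,d\eta|_{\dO}$. If $J_0F$ is microlocalized near $(p_0,\xi_0)$, the outgoing solution with Dirichlet data $J_0F$ equals $\mathcal MF=\int e_\eta[A_+]\,\bA_+^{-1}F\,d\eta$ near $p_0$.
\end{itemize}
\end{prop}
All operators below are considered microlocally near this point.

Let $\mu=(|\eta_1|+k^{-2/3})^{1/2}$. We write $\sigma\in S(w)$ if
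\[
|\partial_1^j\partial'^\alpha(k\partial_k)^i\sigma|\lesssim w\mu^{-2j}\qquad\text{for all }j,\alpha,i.
\]
We use a dyadic partition of unity in $\eta_1$, with central piece $|\eta_1|\le2k^{-2/3}$, and label the pieces by the size of $\mu$. The other pieces in $\eta_1<0$ are called hyperbolic.

Let $\mathrm{Op}(w)$ consist of the operators $F\mapsto\int\sigma(\eta,u)F(\eta+u/k)\,du$, where $\sigma(\cdot,u)\in S(w)$ has seminorms rapidly decreasing in $u$. Semiclassical pseudodifferential operators of order $0$ belong to $\mathrm{Op}(1)$. One may assume $|u|\le k^{1/6}$, so that the shift is much smaller than $\mu^2$. It follows that $\mathrm{Op}(w)\mathrm{Op}(w')\subset\mathrm{Op}(ww')$ and that, on each piece,
\begin{equation}\label{action}
\mathrm{Op}(w):\ e^{ik\Psi}S(w')\to e^{ik\Psi}S(ww')\qquad\text{if $\Psi$ is real and }\nabla_\eta\Psi\in S(1).
\end{equation}

Define $J_1$ like $J_0$, with the elliptic symbol $a_0\partial_\nu\zeta+k^{-1}\partial_\nu a_1$. Define $\mathcal C\in\mathrm{Op}(1)$ by requiring that $J_1\mathcal C$ have the symbol $\partial_\nu a_0$. The Cauchy data of $\int e_\eta[A]F\,d\eta$ on $\dO$ are then
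\begin{equation}\label{cauchy}
J_0(\bA F),\qquad J_1(k^{2/3}\bA'+\mathcal C\bA)F .
\end{equation}
In particular $\partial_\nu\mathcal M=J_1\mathcal N$, where $\mathcal N=k^{2/3}\bA_+'/\bA_++\mathcal C$. The first term is elliptic in $S(k\mu)$, and $k\mu\ge k^{2/3}$. A Neumann series gives $\mathcal N^{-1}\in\mathrm{Op}((k\mu)^{-1})$, and
\begin{equation}\label{poisson}
\mathcal P=\mathcal MJ_0^{-1}\quad\text{(Dirichlet)},\qquad\mathcal P=\mathcal M\mathcal N^{-1}J_1^{-1}\quad\text{(Neumann)}.
\end{equation}

For $x\in\overline\Omega$ near $p_0$, let $\bar x$ be its projection on $\dO$, and set
\begin{gather*}
\delta_x=|x-\bar x|,\qquad\lambda_x=(\mu^2+\delta_x)^{1/2},\qquad E_0=\tfrac23(-\eta_1)^{3/2},\\
E_x=\tfrac23(-\zeta(x,\eta))^{3/2}+\theta(x,\eta)-\theta(\bar x,\eta).
\end{gather*}
Note that $\eta_1-\zeta(x,\eta)$ is $\delta_x$ times a smooth positive function, and that $\theta(x,\eta)-\theta(\bar x,\eta)=O(\delta_x^2)$ with all $\eta$-derivatives. Fix a large constant $C_0$.

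\begin{lemma}\label{rho}
The function $\rho_x=e^{-ik\theta(\bar x,\eta)}e_\eta[A_+](x)/\bA_+$ belongs to
\begin{enumerate}
\item $e^{ik(E_x-E_0)}S((\mu/\lambda_x)^{1/2})$ on hyperbolic pieces;
\item $e^{ikE_x}S((\mu/\lambda_x)^{1/2}(k\mu^3)^{-N})$ on the other pieces, if $\delta_x\ge C_0\mu^2$;
\item $S(1)$ on the other pieces, if $\delta_x<C_0\mu^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first two cases $-\zeta\sim\lambda_x^2$, and we apply \eqref{airy} and the decay of $1/A_+$ at $+\infty$. In the third case, the growth of $|A_+|$ gives $|\rho_x|\lesssim e^{-ck\mu\delta_x}$. Each derivative $\mu^2\partial_1$, $\partial'$ or $k\partial_k$ costs at most a power of $1+k\mu\delta_x$, because $A_+'/A_+$ is a symbol of order $1/2$.
\end{proof}

\subsection{The glancing part for a source close to the boundary}

\begin{prop}\label{nearform}
Let $Q$ be a pseudodifferential operator of order $0$ on $\dO$, microlocalized near $(p_0,\xi_0)$. For $x,y\in\Omega$ near $p_0$, the function $\mathcal PQ\mathsf BG_0(\cdot,y)(x)$ is $k^{d-2}$ times a sum, over the dyadic pieces, of integrals
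\begin{equation}\label{Imu}
I_\mu=\int e^{ik(\theta(\bar x,\eta)-\theta(\bar y,\eta)+\Xi)}\sigma\,d\eta,\qquad\sigma\in S((\lambda_x\lambda_y)^{-1/2}).
\end{equation}
On a hyperbolic piece there are two terms, with $\Xi=E_x+E_y-2E_0$ (reflected) and $\Xi=E_x+E_y$ (transmitted). On the other pieces, $\Xi$ is the sum of the $E_z$, $z\in\{x,y\}$, for which $\delta_z\ge C_0\mu^2$; if there is such a $z$, the symbol gains $(k\mu^3)^{-N}$. Here $E_y$ is defined with $-\theta$ in place of $\theta$.
\end{prop}
\begin{proof}
We first put the layer potentials in Airy form; compare \cite{Ga}. A tilde will mean that $(\theta,a_0,a_1)$ is replaced by $(-\theta,\overline{a_0},\overline{a_1})$, which solves the same equations. For $j=0,1$, define
\[
w_j=\int\bAi^{(j)}\,\tilde e_\eta[A_+]F\,d\eta\ \text{ in }\Omega,\qquad w_j=\int\bA_+^{(j)}\,\tilde e_\eta[\Ai]F\,d\eta\ \text{ in }\Theta .
\]
Let $\varrho=\min\{\zeta_+,\operatorname{dist}(\cdot,\dO)\}$. The errors in the eikonal and transport equations are $O(\varrho^\infty)$, and the products of Airy functions are $O(k^Ce^{-ck\varrho^{3/2}})$. So $w_j$ solves the Helmholtz equation on both sides of $\dO$, up to negligible terms.

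Let $\omega=\Ai A_+'-\Ai'A_+$, a non-zero constant. By \eqref{cauchy}, the jumps of $(w_j,\partial_\nu w_j)$ are
\[
(0,\ \omega k^{2/3}\tilde J_1F)\quad(j=0),\qquad-\omega(\tilde J_0F,\ \tilde J_1\tilde{\mathcal C}F)\quad(j=1).
\]
In the hyperbolic region the phases are $-\theta+E_0\mp\frac23(-\zeta)^{3/2}$ inside $\Theta$, and $-\theta\pm E_0+\frac23(-\zeta)^{3/2}$ outside. They describe the two halves of the chord issued from the source, its continuation, and the ray which leaves directly. All these rays, and their glancing limits, go forward from the source. The error made in cutting off $w_j$ to a fixed ball about $p_0$ therefore sends no ray back near $p_0$. Hence, near $p_0$, $w_j$ is the outgoing layer potential with the above jumps.

The transpose of $J_i^{-1}Q$ is $k^n$ times an operator with the same phase as $\tilde J_0$. Transposing the formulas just obtained gives
\[
J_i^{-1}Q\mathsf BG_0(\cdot,y)=k^n\big(k^{-2/3}\mathcal C_1\bAi+\mathcal C_2\bAi'\big)\bA_+\,e^{-ik\theta(\bar y,\eta)}\tilde\rho_y,
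\]
with $\mathcal C_1,\mathcal C_2\in\mathrm{Op}(1)$, and $\mathcal C_2=0$ in the Dirichlet case.

On hyperbolic pieces, $k^{1/3}\mu\,\bAi\,\bA_+$ and $\bAi'\bA_+$ belong to $S(1)+e^{2ikE_0}S(1)$. On the other pieces they belong to $S(1)$. It remains to apply \eqref{poisson}, \eqref{action} and Lemma \ref{rho}. In the Neumann case, the extra factor $k\mu$ is compensated by $\mathcal N^{-1}$.
\end{proof}

\subsection{The glancing part for a distant source}\label{distant}
Let $y_0\ne p_0$, possibly at infinity, be such that $\nabla\varphi_{y_0}(p_0)=\xi_0$, and let $y$ be near $y_0$. As in \cite{SS,IL,II}, we write the incoming wave in Airy form.

Let $\Sigma$ be the hyperplane through $p_0$ orthogonal to $\xi_0$. The function $e_\eta[\Ai]$ is $k^{1/3}$ times an integral in $s$ with phase $\theta+s\zeta+s^3/3$. By the eikonal equations,
\begin{equation}\label{rank}
\nabla\zeta\ \text{ and }\ \partial'\nabla\theta\ \text{ span }\xi_0^\perp\ \text{ at }(p_0,0).
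\end{equation}
Thus $F\mapsto\int e_\eta[\Ai]F\,d\eta|_\Sigma$ is an elliptic Fourier integral operator. A free solution microlocalized near the ray is determined by its trace on $\Sigma$. Inverting the operator, we obtain, near $p_0$,
\begin{equation}\label{Fy}
\begin{gathered}
u_y=k^{n+2/3}\int e_\eta[\Ai]F_y\,d\eta,\\
F_y(\eta)=\int_\Sigma\int e^{ik(\varphi_y(z)-\theta(z,\eta)-s\zeta(z,\eta)-s^3/3)}\sigma\,ds\,dz,
\end{gathered}
\end{equation}
where $\sigma$ is classical of order $0$ and supported near $(z,s,\eta)=(p_0,0,0)$. By \eqref{cauchy} and \eqref{poisson}, near $p_0$,
\begin{equation}\label{mixed}
G-G_0=-\varkappa_yk^{n+2/3}\mathcal MY,\qquad Y=\begin{cases}\bAi\,F_y&\text{(Dirichlet)},\\ \mathcal N^{-1}(k^{2/3}\bAi'+\mathcal C\bAi)F_y&\text{(Neumann)}.\end{cases}
\end{equation}

Consider the phase
\begin{equation}\label{Psi0}
\Psi_0=\theta(x,\eta)+\varphi_y(z)-\theta(z,\eta)-s\zeta(z,\eta)-s^3/3
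\end{equation}
as a function of the $2n$ variables $(z,s,\eta')$. At the base point it is critical. The $(s,\eta')$ block of its Hessian vanishes there, and the mixed block is invertible by \eqref{rank}. So the critical point is non-degenerate. We denote the critical value by $f_0(x,\eta_1)$; it is smooth, also in $y$.

\section{High-frequency case. Estimates when one point is close to $\dO$}\label{secnear}

\begin{prop}\label{propnear}
There is $c_1>0$ such that $\im G$ is Euclidean for $h\le h_0$, $\operatorname{dist}(x,\dO)\le c_1$ and $y\in\Omega$.
\end{prop}
By compactness, it suffices to prove this for $(x,y)$ near a pair $(p_0,y_0)$, with $p_0\in\dO$ and $y_0$ in the compactification of $\overline\Omega$.

\subsection{The case $y_0\ne p_0$}
If the line from $y_0$ is transversal to $\dO$ at $p_0$, geometrical optics gives $G-G_0=\varkappa_ye^{ik\psi}a$, with $\psi$ smooth and $a$ classical of order $0$. This is Euclidean.If the line is tangent, we use \eqref{mixed}, \eqref{action} and Lemma \ref{rho}. The phase is $\Psi_0+\Xi$, where $\Xi=E_x$ or $E_x-2E_0$ on hyperbolic pieces, and $\Xi=E_x$ or $0$ on the others. The $\eta'$-derivatives of $\Xi$ are small, and $\partial_1\Xi\in S(1)$. Stationary phase in $(z,s,\eta')$ leaves
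\[
\varkappa_y\,k^{1/2}\int e^{ikf}\sigma\,d\eta_1,\qquad\sigma\in S(\lambda_x^{-1/2}),\qquad f''=\partial_1^2\Xi+O(1).
\]
On hyperbolic pieces, $f''\sim1/\lambda_x$ for the first phase and $-f''\sim1/\mu$ for the second. By Lemma \ref{vdc}, the sum of the coefficients of $\varkappa_y$ is bounded. On the other pieces, $\bAi$ and $\bAi'$ decay rapidly, and the trivial bound $(k\mu^3)^{1/2-N}$ is summable. So $G-G_0$ is Euclidean.

\subsection{The case $y_0=p_0$: non-glancing parts}
Put $D=|\bar x-\bar y|$ and $\delta=\delta_x+\delta_y$. Insert a microlocal partition of unity on $\dO$ between $\mathcal P$ and $\mathsf B$ in \eqref{scat}. The pieces supported away from $p_0$ are negligible.

For large tangential frequencies we take a real function $Q_\infty$ of $-k^{-2}\Delta_{\dO}$, supported in $|\xi|\ge2$. Both $(\mathcal P-\overline{\mathcal P})Q_\infty$ and $Q_\infty\mathsf B\im G_0$ are negligible by ellipticity. So this piece does not contribute to $\im G$.

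A compactly microlocalized hyperbolic or elliptic piece contributes a term $k^{d-2}\int e^{ik\Psi}\sigma\,d\xi$, with $\sigma$ classical of order $0$. In tangential coordinates at $p_0$,
\[
\Psi=(\bar x-\bar y)\cdot\xi+\delta\sqrt{1-|\xi|^2}+o(D+\delta)\quad\text{in }C^\infty_\xi,\quad\text{as }x,y\to p_0 .
\]
In the elliptic case the root has positive imaginary part and $\im\Psi\gtrsim\delta$. In the hyperbolic case the critical points of $\Psi/(D+\delta)$ are uniformly non-degenerate. In both cases we get \eqref{eucl} with $T=D+\delta$.

\subsection{The case $y_0=p_0$: glancing part}
\begin{lemma}
If the microsupport of $Q$ is small and $x,y$ are close to $p_0$, the integrals \eqref{Imu} satisfy $\sum_\mu\|I_\mu\|_D\lesssim(1+kD)^{-n/2}$.
\end{lemma}
\begin{proof}
Let $\lambda=(\mu^2+\delta)^{1/2}$, which is as small as we wish. Define
\[
L=\frac\delta\lambda,\quad\kappa=\frac{\delta}{\lambda^2\mu}\quad\text{(reflected)};\qquad L=\lambda,\quad\kappa=\frac1{\lambda_x}+\frac1{\lambda_y}\quad\text{(transmitted)}.
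\]
On the other pieces, set $L=0$ if $\Xi=0$, and $L=\lambda$ if not. On hyperbolic pieces $\sqrt{-\zeta(x,\eta)}-\sqrt{-\eta_1}\sim\delta_x/\lambda_x$. Differentiating $E_x$ and $E_y$, we find in all cases
\begin{equation}\label{Xi1}
-\partial_1\Xi\sim L,\qquad\partial_1\Xi\in S(L),\qquad|\partial'^\alpha\Xi|\lesssim L\lambda^2\quad(|\alpha|\ge0),
\end{equation}
and on hyperbolic pieces
\begin{equation}\label{Xi2}
|\partial_1^2\Xi|\sim\kappa\gtrsim L/\lambda^2,\qquad\kappa\lambda_x\lambda_y\gtrsim L .
\end{equation}
The second derivative is negative for the reflected term and positive for the transmitted one. Moreover
\begin{equation}\label{Xi3}
kL\lambda^2\lesssim(1+kL\mu^2)^3 .
\end{equation}
Indeed, either $\lambda\sim\mu$, or $L\sim\lambda$ and we use $k\mu^2\ge k^{1/3}$.

Write $\theta(\bar x,\eta)-\theta(\bar y,\eta)=D\phi(\eta)$. Then $\phi$ is $C^\infty$-close to $e\cdot\nabla\theta(p_0,\eta)$ for some unit tangent vector $e$. The map $\eta\mapsto\nabla\theta(p_0,\eta)$ is a local diffeomorphism onto the tangent space, and it sends $\{\eta_1=0\}$ to the unit sphere. Hence one of the following holds throughout the support:
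\begin{itemize}
\item[(a)] $|\partial'\phi|\gtrsim1$;
\item[(b)] $e$ is close to $\pm\xi_0$, $|\partial_1\phi|\gtrsim1$, and $\phi(\eta_1,\cdot)$ has a definite Hessian and a critical point near $0$.
\end{itemize}
Fix $\varepsilon>0$, small in terms of the bounds on $\phi$. We claim that
\begin{equation}\label{nonstat}
\|I_\mu\|_D\lesssim\mu\,(1+kD)^{-\frac{n-1}2}(1+kD\mu^2)^{-N},
\end{equation}
unless (b) holds and $\varepsilon D<L<D/\varepsilon$. The factor $\mu$ is the trivial bound for $I_\mu$.

If $L\ge D/\varepsilon$, each integration by parts in $\eta_1$ gains $1+kL\mu^2$. By \eqref{Xi3}, this gain allows us to treat $e^{ik\Xi}$ as part of the amplitude, in both $\eta'$ and $k$. We then integrate in $\eta'$ with the phase $kD\phi$. If $L<D/\varepsilon$, the $\eta'$-derivatives of $\Xi/D$ are small. In case (a) we integrate by parts in $\eta'$. In case (b), with $L\le\varepsilon D$, we integrate by parts in $\eta_1$ and apply stationary phase in $\eta'$. This proves \eqref{nonstat}, whose sum over $\mu$ is $O((1+kD)^{-n/2})$.

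There remains case (b) with $L\sim D$, and we may assume $kD\ge1$. Stationary phase in $\eta'$ gives
\[
(kD)^{-\frac{n-1}2}\int e^{ikf}\sigma\,d\eta_1,\qquad\sigma\in S((\lambda_x\lambda_y)^{-1/2}),
\]
with $|f|\lesssim D$ and $f''=\partial_1^2\Xi+O(D)$. For each of the two hyperbolic terms, $L$ is monotone in $\mu$, so the pieces concerned cover an interval. By \eqref{Xi2}, $|f''|\sim\kappa$ there. Lemma \ref{vdc} bounds the sum of the $\eta_1$-integrals by $\sup(k\kappa\lambda_x\lambda_y)^{-1/2}\lesssim(kD)^{-1/2}$. On the other pieces $\lambda\sim D$, and the integral is at most
\[
C\mu^2(\mu D)^{-1/2}(k\mu^3)^{-N}=C(kD)^{-1/2}(k\mu^3)^{1/2-N}.
\]
This is summable. The lemma and Proposition \ref{propnear} follow.
\end{proof}

\section{High-frequency case. Estimates when both points are away from $\dO$}\label{secfar}

Now $x$ and $y$ are at distance at least $c_1$ from $\dO$. For $p\in\dO$ and $z\in\{x,y\}$, set
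\[
r_z=|z-p|,\qquad e_z=\frac{z-p}{r_z},\qquad\beta_z=e_z\cdot\nu,\qquad b=|\beta_y|+k^{-1/3}.
\]
The source $y$ illuminates the set $\{\beta_y>0\}$, whose boundary is the apparent contour. By strict convexity, $|\nabla\beta_y|\gtrsim1$ where $\beta_y$ is small. Hence
\begin{equation}\label{strip}
\operatorname{area}\{|\beta_y|\le s\}\lesssim s .
\end{equation}

\subsection{The field on the boundary}
Define $m_1(p,y)$ by $\partial_\nu G=-ikm_1G_0$ in the Dirichlet case, and by $G=m_1G_0$ in the Neumann case. Let $\iota=1$ and $\iota=0$ respectively. The next lemma is a form, for point sources, of the corrected Kirchhoff approximation of \cite{MT85}.

\begin{lemma}\label{kirch}
With derivatives in $p$ and in the compactified variable $y$,
\begin{equation}\label{m1}
|\partial^\alpha(k\partial_k)^im_1|\lesssim b^{\iota-|\alpha|}\big(1+k^{1/3}(\beta_y)_-\big)^{-N}.
\end{equation}
Where $\beta_y\ge k^{-1/3}$, the difference $m_1-2\beta_y^\iota$ satisfies the same bounds with an additional factor $(kb^3)^{-1}$.
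\end{lemma}
\begin{proof}
Away from the contour this is geometrical optics. Near it, \eqref{cauchy}, \eqref{Fy} and \eqref{mixed} give, respectively,
\[
\partial_\nu G=-\omega\varkappa_yk^{n+4/3}J_1(F_y/\bA_+),\qquad G=\omega\varkappa_yk^{n+4/3}J_0\mathcal N^{-1}(F_y/\bA_+).
\]
After stationary phase in $(z,s,\eta')$, $m_1$ is a sum over dyadic pieces of
\begin{equation}\label{mpiece}
k^{1/2}\int e^{ik\Psi}\sigma\,d\eta_1,\qquad\sigma\in S(\mu^{\iota-1/2}),
\end{equation}
with $\sigma$ smooth in $(p,y)$. On hyperbolic pieces $\Psi=f_0-\varphi_y-E_0$. On the others $\Psi=f_0-\varphi_y$, and $\sigma$ gains $(k\mu^3)^{-N}$.

The same reduction applied to \eqref{Fy} represents $u_y(p)$ with the phase $f_0+s\eta_1+s^3/3$. This phase has a single critical point $(s,\eta_1)=(s_c,-s_c^2)$, which is non-degenerate. Comparing with \eqref{incident}, we see that the critical value is $\varphi_y(p)$. Comparing normal derivatives gives $s_c\partial_\nu\zeta=-\beta_y$, so $s_c$ is a smooth positive multiple of $\beta_y$.

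The function $H(s)=f_0(p,-s^2)-\frac23s^3-\varphi_y(p)$ therefore satisfies
\[
H(s_c)=0,\qquad H'(s)=-2s\big(s+\partial_1f_0(p,-s^2)\big),
\]
and the last bracket has a simple zero at $s_c$. Evaluating $H$ and this bracket at $s=0$, we obtain
\[
f_0-\varphi_y=g_1\beta_y^3-g_2\beta_y\eta_1+g_3\eta_1^2,\qquad g_j\text{ smooth},\quad g_2>0 .
\]
Thus $\Psi=O((b+\mu)^3)$ and $\partial_1\Psi=O(b+\mu)$, and these bounds are stable under $b\partial_{p,y}$ and $\mu^2\partial_1$.

We have $|\partial_1\Psi|\gtrsim b+\mu$ on the hyperbolic pieces, unless $\beta_y>0$ and $\mu\sim\beta_y$. The same holds on the other pieces if $\mu\ll b$. On all these pieces, each integration by parts gains $k\mu^2(b+\mu)\ge k^{1/3}(b+\mu)$. The remaining non-hyperbolic pieces already decay rapidly in this quantity. Altogether these pieces contribute $O(b^{\iota-|\alpha|}(kb^3)^{-N})$ to the left side of \eqref{m1}.

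There are boundedly many hyperbolic pieces with $\mu\sim\beta_y>0$. On them, stationary phase applies with large parameter $kb^3$, and the critical value is $H(s_c)=0$. This gives \eqref{m1}.

Finally, by \eqref{airy}, each symbol used on a hyperbolic piece has a leading term homogeneous in $k$, with relative error in $S((k\mu^3)^{-1})$. So $m_1$ has a leading term independent of $k$, with the stated error. Letting $k\to\infty$ at a fixed illuminated point identifies this term with the geometrical optics value $2\beta_y^\iota$.
\end{proof}

Green's formula now gives
\begin{equation}\label{green}
G-G_0=k^{d-2}(|x||y|)^{-n/2}\,\mathcal I,\qquad\mathcal I=\int_{\dO}e^{ik\Phi}m\,dp,\qquad\Phi=r_x+r_y .
\end{equation}
Here $m=i\,a(p,x)a(p,y)m_1m_2$, with $a$ from \eqref{incident}. In the Dirichlet case $m_2=1$. In the Neumann case $m_2=-\beta_x+O(1/k)$ is smooth. In both cases
\begin{equation}\label{m}
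|\partial^\alpha(k\partial_k)^im|\lesssim(b+|\beta_x|)\,b^{-|\alpha|}\big(1+k^{1/3}(\beta_y)_-\big)^{-N}.
\end{equation}

\subsection{Dispersive bounds}\label{count}
By symmetry we may assume $|x|\sim\ell\lesssim|y|$. Let $R=k/\ell$ be the Fresnel number and $T=|x|+|y|$; note that $\Phi\sim T$. We shall prove
\begin{equation}\label{goal}
\|\mathcal I\|_T\lesssim R^{-n/2}+R^{-1}\min\{1,k^{2/3}/R\}^N\qquad(R\ge1).
\end{equation}
For $R\le1$ the bound $R^{-n/2}$ is trivial. The first term of \eqref{goal} is the Euclidean one. The second is $\Pi R^{-n/2}$, and it is smaller than the first if $d\le3$. By \eqref{wiener}, the part $|s|\ll T$ of the measure is negligible. So \eqref{goal} completes the proof of Proposition \ref{main} for $h\le h_0$.

Let $\nabla$ now denote the gradient on $\dO$, and put
\[
v=e_x+e_y,\qquad\gamma=\beta_x+\beta_y,\qquad\alpha=(k\ell)^{-1/2},\qquad V=|v|+\alpha .
\]
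Then $v=\gamma\nu-\nabla\Phi$, $k\alpha=R^{1/2}$ and $k^{-1}\le\alpha\lesssim k^{-1/2}$. Define a metric on $\dO$ and a weight by
\begin{gather*}
g_p(w)=R\,|w\wedge e_x|^2+(kV+b^{-2})|w|^2,\\
\Lambda(p)=1+\sup_{g_p(w)\le1}k|\nabla\Phi\cdot w|+k^{1/3}(\beta_y)_- .
\end{gather*}

\begin{lemma}\label{cells}
We have $\|\mathcal I\|_T\lesssim\int_{\dO}(b+|\beta_x|)\Lambda(p)^{-N}dp$.
\end{lemma}
\begin{proof}
Near $p$, write the points of $\dO$ as $p+P$, where $P=w-f(w)\nu$, $w$ is tangent at $p$ and $f(w)=O(|w|^2)$. On a cell $g_p(w)\le\varepsilon^2$ we have
\[
|w|\le\varepsilon b,\qquad|w|^2\le\varepsilon^2R^{-1/2},\qquad|v||w|\lesssim\varepsilon k^{-1/2}.
\]
Hence $|P\wedge e_z|\lesssim\varepsilon R^{-1/2}$ for both $z=x$ and $z=y$.

So $e_x,e_y$ vary by $O(\varepsilon\alpha)$ on the cell, $b$ varies by $O(\varepsilon b)$, and the tangent plane turns by $O(|w|)$. Since $R(\alpha^2+|w|^2)\lesssim kV$, the metric $g$ is slowly varying. There is thus a partition of unity subordinate to boundedly overlapping cells, bounded in $C^\infty$ in $g_p$-orthonormal coordinates \cite[Lemma 18.4.4]{Ho}.

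With $e_z,r_z,\gamma$ evaluated at $p$, we have the exact identity
\[
\Phi(p+P)=\Phi(p)+\nabla\Phi\cdot w+\gamma f(w)+\sum_z\frac{|P\wedge e_z|^2}{|z-p-P|+r_z-e_z\cdot P}.
\]
The last two terms, multiplied by $k$, are bounded in $C^\infty$ in those coordinates. In particular $\Lambda$ is comparable to a constant on the cell. We put these terms in the amplitude, integrate by parts against the linear phase, and use \eqref{m} and \eqref{wiener}.
\end{proof}

For a large number $\Lambda$, let $\mathcal E_\Lambda=\{\Lambda(p)\le\Lambda\}$. We write $A\lp B$ for $A\lesssim\Lambda^CB$, with $C$ depending only on $d$.

\begin{lemma}\label{counting}
On $\mathcal E_\Lambda$ we have $|\beta_x|+V\lp b$. Moreover there is $C_*$ such that
\[
\int_{\mathcal E_\Lambda\cap\{Rb^2\ge\Lambda^{C_*}\}}b\,dp\ \lp\ R^{-n/2}.
\]
\end{lemma}
\begin{proof}
We may assume $\Lambda\le k^c$ for a small $c>0$, since otherwise both statements are trivial. On $\mathcal E_\Lambda$, for tangent $w$,
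\begin{equation}\label{grad}
|\nabla\Phi\cdot w|\le\Lambda\big(\alpha|w\wedge e_x|+\epsilon|w|\big),\qquad\epsilon=(V/k)^{1/2}+(kb)^{-1}.
\end{equation}
Let $\tau$ be the tangential part of $e_x$. Then $|\tau\wedge e_x|\le|\beta_x|$, and $\beta_x^2-\beta_y^2=2\nabla\Phi\cdot\tau+|\nabla\Phi|^2$. Therefore
\begin{equation}\label{two}
|\nabla\Phi|\lp\alpha+\epsilon,\qquad|\gamma|\,|\beta_x-\beta_y|\lp\alpha|\beta_x|+\alpha^2+\epsilon .
\end{equation}
The first inequality gives $V\lp|\beta_x|+b$. The second then gives
\[
\beta_x^2\lp b^2+\alpha|\beta_x|+\big((|\beta_x|+b)/k\big)^{1/2}.
\]
As $kb^3\ge1$, it follows that $|\beta_x|\lp b$. This is the first assertion.

Let $X=kVb^2$, so that $\epsilon=Vb(X^{-1/2}+X^{-1})$. For a large $C_1$, we distinguish three kinds of points of $\mathcal E_\Lambda$:
\begin{itemize}
\item diffracting points, where $X\le\Lambda^{C_1}$;
\item direct points, where $X>\Lambda^{C_1}$ and $V\le\Lambda^{C_1}\alpha$;
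\item reflecting points, where $X>\Lambda^{C_1}$ and $V>\Lambda^{C_1}\alpha$.
\end{itemize}
Since $X\lp kb^3$ and $\beta_y\ge-\Lambda k^{-1/3}$, we have $\beta_y\sim b$ in the last two cases.

\emph{Direct points.} Here $|v|\lp\alpha$ is much smaller than $b$. The distance from $p$ to the line $xy$ is $r_xr_y|e_x\wedge e_y|/|x-y|\lesssim\ell|v|\lp R^{-1/2}$. The direction $e$ of this line satisfies $|\nu\cdot e|\sim b$. Projection along $e$ is at most two-to-one on $\dO$ and has Jacobian $|\nu\cdot e|$. So $\int b\,dp\lp R^{-n/2}$ over the direct points.

For the other two kinds, we fix the dyadic size of $b$ and compare two points $p$ and $p'=p+P$ of the same kind; primes refer to $p'$. Let $\varrho=|P\wedge e_x|\sim|P\wedge e_x'|$. We have
\[
(e_z-e_z')\cdot P=\tfrac12(r_z+r_z')|e_z-e_z'|^2,
\]
which is non-negative, and at least $c\varrho^2/\ell$ for $z=x$. Also $-\nu\cdot P\sim\nu'\cdot P\sim|P|^2$, by strict convexity. We add these identities and use $v=\gamma\nu-\nabla\Phi$ and \eqref{grad}:
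\begin{equation}\label{mono}
c\varrho^2/\ell+\gamma|\nu\cdot P|+\gamma'|\nu'\cdot P|\lesssim\Lambda\big(\alpha\varrho+\alpha|P|^2+(\epsilon+\epsilon')|P|\big).
\end{equation}
Recall that the part of a convex hypersurface lying in a ball of radius $s$, and within distance $s'$ of a line, has area $O(s\,s'^{\,n-1})$.

\emph{Reflecting points.} If $C_1$ is large, \eqref{two} gives $|\gamma|\sim V$ and then $|\beta_x-\beta_y|\ll b$. Thus $\gamma\sim V\sim b\gg\Lambda\alpha$ and $\epsilon\sim(b/k)^{1/2}$. Now \eqref{mono} yields $\varrho^2/\ell+b|P|^2\lp1/k$. These points contribute at most
\[
\Lambda^Cb\,(kb)^{-1/2}R^{-\frac{n-1}2}=\Lambda^C(b/\ell)^{1/2}R^{-n/2},
\]
which is summable over dyadic $b\lesssim1$.

\emph{Diffracting points.} Here $|\gamma|+\alpha\lp(kb^2)^{-1}$ and $\epsilon\lp(kb)^{-1}$. Split $P$ into its components along $e_x$ and orthogonal to it in the inequality $|P|^2\lesssim(\nu'-\nu)\cdot P$. Since $|e_x-e_x'|\lesssim\varrho$, this gives
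\[
|P|\lesssim\varrho+|\beta_x|+|\beta_x'|\lp\varrho+b .
\]
Then \eqref{mono} implies $R\varrho^2\lp1+\varrho^2/b^2$. If $Rb^2\ge\Lambda^{C_*}$ with $C_*$ large, the last term is absorbed. Hence $\varrho\lp R^{-1/2}$ and $|P|\lp b$. These points contribute at most
\[
\Lambda^Cb^2R^{-\frac{n-1}2}=\Lambda^C(k\alpha b^2)R^{-n/2}.
\]
The sum over dyadic $b$ is geometric, and it stops at $k\alpha b^2\le X\le\Lambda^{C_1}$.
\end{proof}

By \eqref{strip}, the remaining set $\{Rb^2<\Lambda^{C_*}\}$ satisfies $\int b\,dp\lp R^{-1}$. Since $b\ge k^{-1/3}$, it is empty unless $\Lambda^{C_*}>Rk^{-2/3}$. Summing over dyadic $\Lambda$ in Lemma \ref{cells} proves \eqref{goal}.

\subsection{Proof of the $L^q$ estimate}
Let $d\ge4$. For $h\ge h_0$, \eqref{Lq} follows by interpolating \eqref{free} with the $L^2$ bound. Let $h\le h_0$ and $\frac{2d}{d-2}\le q<\frac{2n}{n-2}$. We shall split $W_h(t)=W'+W''$ with
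\begin{equation}\label{split}
\|W'\|_{L^1\to L^\infty}\lesssim\mathfrak d,\qquad\|W''\|_{L^{q'}\to L^q}\lesssim\mathfrak d^{1-2/q},\qquad\mathfrak d=\mathfrak d(h,t).
\end{equation}
This suffices. Indeed, for two sets $U,U'$ with $M=|U||U'|$,
\[
|\langle W_h(t)1_U,1_{U'}\rangle|\lesssim\min\{M^{1/2},\ \mathfrak dM+\mathfrak d^{1-2/q}M^{1/q'}\}\lesssim\mathfrak d^{1-2/q}M^{1/q'} ,
\]
and real interpolation with the $L^2$ bound gives \eqref{Lq} for all smaller exponents.

Decompose the kernel into blocks $|x|\in[i,i+1)$, $|y|\in[j,j+1)$. By symmetry, let $\ell=i\le j$. A block is put in $W'$ if $R$ is bounded or $\ell\le h^{-1/4}$, since then $\Pi\lesssim1$. It is also put in $W'$ if $||t|-i-j|\ge C$, by integration by parts in $k$ in \eqref{stone} and \eqref{green}. Only boundedly many blocks remain in each row and each column, so it is enough to treat one of them.

Fix a small $\varepsilon>0$, and decompose $m$ dyadically in $b$. By Lemmas \ref{cells} and \ref{counting}, a loss can only come from points where $Rb^2+|v|/b\lesssim\Lambda(p)^C$. The pieces with $Rb^2>R^\varepsilon$ therefore have a Euclidean sum, and go into $W'$.

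For the other pieces, $b\ge k^{-1/3}$ forces $1/\ell\lesssim R^\varepsilon b$. Partition the directions of $x$ and $y$ into caps of diameter $b$. We have $v=x/|x|+y/|y|+O(1/\ell)$. So, for the same reason, pairs of caps which are not antipodal to within $CR^\varepsilon b$ go into $W'$. What is left is $W''$; in it each cap is paired with $O(R^{n\varepsilon})$ caps.

Fix such a pair, near the directions $\mp e$. The amplitude is $O(R^\varepsilon b)$, and it is supported in $|\nu\cdot e|\lesssim R^\varepsilon b$. By \eqref{m}, it is smooth in $x$ and $y$ at the scale of the caps and of the shells, and a Fourier expansion separates these variables.

Foliate the strip by the sets $\Gamma_c=\{\nu\cdot e=c\}$. In polar coordinates $(r,\vartheta)$, let
\[
\mathcal T_cf(r,\vartheta)=\int_{1/2}^2\int_{\Gamma_c}e^{i\varsigma|r\vartheta-p|/h}f(\varsigma,p)\,dp\,d\varsigma .
\]
Our operator is a superposition, over $c$ and the Fourier modes, of products of $\mathcal T_c$, a multiplier of size $O(R^\varepsilon b)$, and the transpose of $\mathcal T_c$.

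On the shell of index $i$, after subtracting $\varsigma i$, the phase is $C^\infty$-close to $\varsigma(r-i-\vartheta\cdot p)$. The same holds for $j$. The gradient of this phase in $(r,\vartheta)$ parametrizes the cone over the projection of $\Gamma_c$ along $\vartheta$. That projection is close to the outline of $\Theta$, which has positive curvature. The cone thus has $d-2$ non-vanishing curvatures, and \eqref{ST} gives
\[
\|\mathcal T_c\|_{L^2\to L^q(dr\,d\vartheta)}\lesssim h^{d/q}.
\]
We restore the factors in \eqref{stone} and \eqref{green} and the volume elements, and use $j\sim|t|$. The norm of the block is at most a constant times
\[
h^{-d}(ij)^{-\frac n2+\frac nq}h^{\frac{2d}q}R^{C\varepsilon}\sum_{Rb^2\le R^\varepsilon}b^2\ \lesssim\ \mathfrak d^{1-2/q}\,R^{\frac n2-\frac nq-1+C\varepsilon}.
\]
The last exponent is negative for small $\varepsilon$. This proves \eqref{split}.

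\subsection{Lower bounds for the ball}
We use the configuration of \cite{IL}, with unequal distances. Let $\Theta$ be the unit ball and $d\ge4$. Take $x=-\ell e$ and $y=\ell'e$, where $|e|=1$, $\ell'\ge\ell=Mh^{-1/3}$, and $M$ is a large constant.

With $z=p\cdot e$, we have $\beta_y=z+O(1/\ell)$ and $\beta_x=-z+O(1/\ell)$. The phase depends only on $z$, and
\[
\Phi'(z)=-z/\ell_*+O(\ell^{-2}),\qquad1/\ell_*=1/\ell+1/\ell' .
\]
These expansions can be differentiated. So $\Phi$ has a non-degenerate maximum $T_0\sim\ell'$ at a point $z_0=O(1/\ell)$.

The region $|z|\ge\frac12$ contributes $O(R^{-n/2})$ to $\mathcal I$, since the poles are non-degenerate critical points of $\ell\Phi$. By Lemma \ref{kirch}, for both boundary conditions, $m$ is a non-zero constant times $z_+$, smoothed at scale $k^{-1/3}$, up to an error whose $j$-th derivative is $O(k^{-1/3}(|z|+k^{-1/3})^{-j})$. We rescale $z-z_0$ by $R^{-1/2}\sim M^{1/2}k^{-1/3}$, and use $\int_0^\infty ue^{-iu^2/2}du=-i$. For $h$ small in terms of $M$,
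\begin{equation}\label{spot}
\mathcal I=c\,\frac{\ell_*}k\,e^{ikT_0}+O(M^{-1/2}R^{-1})\quad\text{in }\|\cdot\|_{T_0},\qquad c\ne0 .
\end{equation}
For large $M$, this exceeds the Euclidean size $R^{-n/2}$ by the factor $R^{(d-3)/2}\sim h^{-(d-3)/3}$.

Insert \eqref{spot} in \eqref{green} and \eqref{stone}. For waves we choose $\ell'$ so that $T_0=|t|$, and the $k$-integral of the main term does not oscillate. For the Schr\"odinger equation we choose $T_0=2|t|k_*$, where $hk_*$ is a fixed point at which $\chi>0$, and apply stationary phase at $k_*$. This proves the lower bounds in Theorem \ref{thm2}.

Finally, take $\ell'=\ell$ and $t=T_0$. Move $x$ and $y$ by at most $\varepsilon h$ along $e$, and by at most $\varepsilon\ell h$ orthogonally to $e$. Then $k\Phi$ changes by $O(\varepsilon)$ in $C^\infty(\dO)$, so \eqref{spot} persists with an additional error $O(\varepsilon/R)$. We test $W_h(t)$ on the indicator functions of these two boxes, whose volume is comparable to $h^d\ell^n\sim\mathfrak d^{-1}R^{-n/2}$. This gives
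\[
\|W_h(t)\|_{L^{q'}\to L^q}\gtrsim\mathfrak d^{1-2/q}R^{\frac n2-1-\frac nq}.
\]
As $R\to\infty$ when $h\to0$, \eqref{Lq} fails for $q>\frac{2n}{n-2}$.

\section{Small frequency case}\label{seclow}

It remains to prove that $\im G$ is Euclidean for $h\ge h_0$. We use the expansion in distorted plane waves,
\begin{equation}\label{distorted}
\im G=c_dk^{d-2}\int_{\mathbb S^n}U(x,\vartheta)\overline{U(y,\vartheta)}\,d\vartheta,\qquad U=e^{ikx\cdot\vartheta}+U_s,
\end{equation}
where $U_s$ is outgoing and $\mathsf BU=0$.

By the low energy expansion of the resolvent \cite{Va,CD}, the cutoff resolvent and its $k\partial_k$-derivatives are bounded for $0<k\le2/h_0$. The only exception is the Neumann problem for $d=2$, where they are $O(1+|\log k|)$; in that case the data $\partial_\nu e^{ikx\cdot\vartheta}$ are $O(k)$. In all cases, therefore, $U_s$ and its derivatives $\partial_x,\partial_\vartheta,k\partial_k$ are bounded on bounded sets. We claim that
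\begin{equation}\label{Us}
|\partial_\vartheta^\alpha(k\partial_k)^j(e^{-ik|x|}U_s)|\lesssim(1+k|x|)^{-n/2}.
\end{equation}
Outside a ball $\{|x|\le r_0\}$, $U_s$ is the convolution of $G_0$ with a bounded, compactly supported function. For $d\ge3$, \eqref{Us} follows from \eqref{hankel}.

For $d=2$, the angular mean of $U_s$ is a bounded symbol times the ratio $H^{(1)}_0(k|x|)/H^{(1)}_0(kr_0)$, which satisfies \eqref{Us}. The rest of $U_s$ has a source with zero integral. There we may replace $G_0(x,z)$ by $G_0(x,z)-G_0(x,0)$, which removes the logarithm. This proves the claim.

The product of the plane waves in \eqref{distorted} gives $\im G_0$. By \eqref{Us} and stationary phase on $\mathbb S^n$, the other products give terms $k^{d-2}e^{ik(\pm|x|\pm|y|)}\sigma$ with
\[
|(k\partial_k)^j\sigma|\lesssim(1+k|x|)^{-n/2}(1+k|y|)^{-n/2}.
\]
They satisfy \eqref{eucl} with $T=|x|+|y|$. This completes the proof of Proposition \ref{main}, and hence of all the results.

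\section{Appendix}

\subsection{Airy and Hankel functions}
We refer to \cite{Ol}. The function $A_+(z)=\Ai(e^{2i\pi/3}z)$ and its derivative have no real zeros. For $z\ge c>0$,
\begin{equation}\label{airy}
A_+(-z)=e^{\frac23iz^{3/2}}\Sigma(z),\qquad\Ai(-z)=\sum_\pm e^{\pm\frac23iz^{3/2}}\Sigma_\pm(z),
\end{equation}
where $\Sigma,\Sigma_\pm$ are elliptic symbols with expansions in the powers $z^{-1/4-3j/2}$. As $z\to+\infty$, $e^{-\frac23z^{3/2}}A_+(z)$ and $e^{\frac23z^{3/2}}\Ai(z)$ are symbols of the same kind. Hence $A_+'/A_+$ is a nowhere vanishing elliptic symbol of order $1/2$ on $\R$.

With $r=|x-y|$, we have $G_0=\frac i4(k/2\pi r)^{\frac{d-2}2}H^{(1)}_{(d-2)/2}(kr)$, and
\begin{equation}\label{hankel}
|(r\partial_r)^i(k\partial_k)^j(e^{-ikr}G_0)|\lesssim r^{2-d}(1+kr)^{\frac{d-3}2}.
\end{equation}
If $d=2$, $i=j=0$ and $kr\le1$, there is an additional factor $1+|\log kr|$.

\subsection{Oscillatory integrals}
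\begin{lemma}\label{vdc}
Let $f$ be real and independent of $k$ on an interval formed by hyperbolic pieces, with $|f|\lesssim T+h$. Assume that $f''$ has constant sign and that $|f''|\sim\kappa(\mu)$, where $\kappa(2\mu)\sim\kappa(\mu)$ and $\mu^3\kappa(\mu)$ is non-decreasing. If $\sigma_\mu\in S(w(\mu))$ is supported in the piece $\mu$, then
\[
\sum_\mu\Big\|\int e^{ikf}\sigma_\mu\,d\eta_1\Big\|_T\lesssim\sup_\mu\,w\,(k\kappa)^{-1/2}.
\]
\end{lemma}
\begin{proof}
The quantity $Y=k\kappa\mu^4$ at least doubles with $\mu$. Since $f'$ is monotone, $|f'|\gtrsim\kappa\mu^2$ on all pieces except boundedly many, those near the minimum of $|f'|$. On a non-exceptional piece, the trivial bound and one integration by parts give $w(k\kappa)^{-1/2}\min\{Y^{1/2},Y^{-1/2}\}$, which is summable. On an exceptional piece, we bound trivially the part where $|f'|\le(\kappa/k)^{1/2}$ and integrate by parts elsewhere. This gives $w(k\kappa)^{-1/2}$.
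\end{proof}

We also used the following form of the Stein--Tomas theorem \cite{BS}. Let $\phi(z,\xi)$ be smooth and real on $\R^d\times\R^{d-1}$, with mixed Hessian of rank $d-1$. Assume that the hypersurfaces $\xi\mapsto\nabla_z\phi$ have at least $d-2\ge1$ non-vanishing principal curvatures. Then, for $\sigma\in C_0^\infty$,
\begin{equation}\label{ST}
\Big\|\int e^{i\phi(\cdot,\xi)/h}\sigma(\cdot,\xi)f(\xi)\,d\xi\Big\|_{L^q(\R^d)}\lesssim h^{d/q}\|f\|_{L^2},\qquad q\ge\frac{2d}{d-2},
\end{equation}
uniformly under small smooth perturbations of $\phi$.

\end{document}
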